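# Exact asymptotics and extremal polynomials in the Erdős–Herzog–Piranian minimum-area problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Among monic polynomials of degree $n$ with zeros in the closed unit disc, the least area of $\{|p|<1\}$ is asymptotic to $\pi/(2\log n)$. For large $n$ every minimizer has all its zeros on the unit circle, and the area of its lemniscate concentrates on a single radius. We also treat the other levels $\{|p|<t\}$. For fixed $t>1$ the least area is asymptotic to $\pi/(2\log\log n)$. For $t<1$ and large $n$ we solve the problem exactly: up to rotation, $z^n-1$ is the unique minimizer, until a sharp transition at $1-t=\exp(-(\frac12+o(1))n/\log n)$. A main ingredient is the sharp constant in the Nazarov–Polterovich–Sodin area theorem for harmonic functions.

## 1. Introduction

Write $D(a,r)$ for an open disc, $D_r=D(0,r)$, $\mathbb D=D_1$, $\mathbb T=\partial\mathbb D$, and $|E|$ for the area of $E$. Let $\mathcal P_n$ be the set of monic polynomials of degree $n$ with all zeros in $\overline{\mathbb D}$. Put
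$$\Lambda_p(t)=\{z:|p(z)|<t\},\qquad \kappa_n(t)=\min_{p\in\mathcal P_n}|\Lambda_p(t)|.$$
Let $\kappa_n^{\mathbb T}(t)\ge\kappa_n(t)$ be the same minimum with all zeros on $\mathbb T$. Both minima exist by compactness. The problem of determining $\kappa_n(1)$ and its minimizers is due to Erdős and appears in the list of Erdős, Herzog and Piranian [EHP].

### Previously known results

- **Level $t=1$.** After work of Pommerenke [Po] and Wagner [W], Krishnapur, Lundberg and Ramachandran [KLR] proved $\kappa_n(1)\ge c/\log n$. Pendyala [Pe] proved $\kappa_n^{\mathbb T}(1)\le C/\log n$.
- **Levels $t>1$.** Here $\kappa_n(t)\asymp_t 1/\log\log n$ [KLR].
- **Levels $t<1$.** Even the order was unknown. The bounds of [KLR] are $c_tn^{-4}\le\kappa_n(t)\le C_tn^{-1}$. The product inequality in [GQ, §2], arising from work of Price, Sothanaphan and Bloom on the inradius, improves the lower bound to $c_tn^{-2}$.
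- **Minimizers.** In [KLR] it is conjectured that $\kappa_n(t)=\kappa_n^{\mathbb T}(t)$. That paper also asks whether minimizers have all zeros on $\mathbb T$, and what their exact zero configuration is.

### New results

**Theorem 1 (levels $t\ge1$).** Let $B=\min\{n,\log(n/\log t)\}$, with $B=n$ when $t=1$. Uniformly as $B\to\infty$, both $\kappa_n(t)$ and $\kappa_n^{\mathbb T}(t)$ equal
$$\frac{\pi}{2\log B}\left(1+O\Big(\frac{\log\log B}{\log B}\Big)\right).$$
In particular,
$$\kappa_n(1)\sim\frac{\pi}{2\log n},\qquad \kappa_n(t)\sim\frac{\pi}{2\log\log n}\quad\text{for fixed }t>1 .$$
Moreover, suppose $B\to\infty$, $p_n\in\mathcal P_n$ and $|\Lambda_{p_n}(t)|\sim\kappa_n(t)$. Then, after suitable rotations, normalized area measure on $\Lambda_{p_n}(t)$ converges weakly to length measure on the radius $[0,1]$.

The change of variable $w=z^n-1$ gives
$$A_n(t):=|\{|z^n-1|<t\}|=\frac1n\int_{D_t}|1+w|^{2/n-2}\,dA(w).\tag{1.1}$$

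**Theorem 2 (levels $t\le 1$).** Let $0<\varepsilon<1/2$ and $n\ge n_0(\varepsilon)$. Put $t_\pm=1-\exp(-(\tfrac12\pm\varepsilon)n/\log n)$.

(a) If $0<t\le t_-$, then $\kappa_n(t)=A_n(t)$, and the minimizers are exactly the polynomials $z^n-\omega$ with $|\omega|=1$.

(b) If $t_+\le t\le1$, these polynomials are not minimizers.

Furthermore, uniformly for $0<t\le1$,
$$\kappa_n(t)\sim\min\Big\{\frac\pi n\log\frac1{1-t^2},\ \frac{\pi}{2\log n}\Big\}.\tag{1.2}$$

**Theorem 3 (location of zeros).** There is an absolute $n_0$ such that, for $n\ge n_0$ and $0<t\le1$, every minimizer has all its zeros on $\mathbb T$. In particular $\kappa_n(t)=\kappa_n^{\mathbb T}(t)$.

We do not identify the exact minimizers at $t=1$, and for $t>1$ we prove the conjectured equality only asymptotically.

Say that a real harmonic function $u\not\equiv0$ is *$B$-doubling on $D(a,r)$* if
$$u(a)=0,\qquad \sup_{D(a,r)}|u|\le e^B\sup_{D(a,r/2)}|u|.$$
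Nazarov, Polterovich and Sodin [NPS, Theorem 2.2] proved that such a function, with $B\ge3$, satisfies
$$|\{u<0\}\cap D(a,r)|\ge c\,r^2/\log B.\tag{1.3}$$
Apart from textbook analysis, this is the only result we import. We prove its sharp form.

**Theorem 4.** Let $L=\log B$ be large. If $u$ is $B$-doubling on $\mathbb D$, then
$$|\{u<0\}\cap\mathbb D|\ge\frac{\pi}{2L}-C\frac{\log L}{L^2}.$$
For every large $B$, some such $u$ has area at most $\pi/(2L)+C L^{-2}\log L$. If $B\to\infty$ along a sequence and the areas are asymptotic to $\pi/(2L)$, then, after rotations, the normalized area measures converge weakly to length measure on $[0,1]$.

The constant has a simple meaning. An extremal function grows doubly exponentially along a channel of width $\pi/L$. It oscillates so fast there that it is negative on asymptotically half of the channel.

Throughout, $c,C$ are positive constants that may change from line to line. They are absolute unless stated otherwise.

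## 2. A sharp growth inequality

We first show that $\operatorname{Re}f$ is negative on about half of the set where $f'/f$ is large.

**Lemma 5.** Let $Q$ be a square of side $1$, let $z_0\in Q$, and let $Y\ge2$. Suppose $f$ is holomorphic in $D(z_0,8)$, with $|f|\le e^Y$ and $|f(z_0)|\ge1$. Then
$$|Q\cap\{\operatorname{Re}f<0\}|\ge\tfrac12\,|Q\cap\{|f'/f|\ge Y^{0.9}\}|-CY^{-0.2}.$$

*Proof.* Let $a_1,\dots,a_J$ be the zeros of $f$ in $\overline{D(z_0,4)}$. Jensen's formula gives $J\le CY$. The function $g=f/\prod(z-a_j)$ has no zeros in $D(z_0,4)$, and $|g/g(z_0)|\le e^Y$ by the maximum principle. The Borel–Carathéodory inequality gives $|(\log g)''|\le CY$ on $Q$. Hence
$$|(f'/f)'|\le CY+\sum_j|z-a_j|^{-2}\quad\text{on }Q.$$

Divide $Q$ into squares of side $s=1/\lceil Y^{0.7}\rceil$. Discard those within distance $s$ of some $a_j$. Their total area is at most $CYs^2\le CY^{-0.4}$. Put
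$$\Psi(z)=Y+\sum_j\min\{s^{-2},|z-a_j|^{-2}\},\qquad\text{so that}\qquad \int_Q\Psi\le CY\log Y .$$
On each remaining square $q$ we have $\sup_q|(f'/f)'|\le Cs^{-2}\int_q\Psi$.

Suppose such a square contains a point where $|f'/f|\ge Y^{0.9}$. By Taylor's formula at that point, a branch of $\arg f$ differs on $q$ by at most $C\int_q\Psi$ from an affine function with gradient at least $Y^{0.9}$. In one of the two coordinate directions, this affine function changes by at least $cY^{0.2}$ across $q$. Counting periods along segments in that direction gives
$$|q\cap\{\operatorname{Re}f<0\}|\ge s^2\Big(\frac12-CY^{-0.2}-C\int_q\Psi\Big).$$
Sum over these squares and use $s^2Y\log Y\le CY^{-0.2}$. ∎

The next proof uses Carleman's method of differential inequalities. We apply it to the set where the *gradient* of $\log^+|f|$ is large, because that is the set which Lemma 5 controls.

**Proposition 6.** Let $L$ be large and $2/L\le\rho<R\le1$. Let $f$ be holomorphic near $\overline{D_R}$, and put $H(r)=\log\max_{|z|=r}|f|$. Assume
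$$|f|\le1\text{ on }D_{1/L},\qquad L^{200}\le H(\rho)\le H(R)\le e^{2L}.$$
Let
$$\Omega=\{z:\ \rho<|z|<R,\ \ \operatorname{Re}f(z)<0,\ \ \operatorname{dist}(z,\{|f|>1\})<1/L\}.$$
Then, for every $\mu\in[L/2,2L]$,
$$\log\frac{H(R)}{H(\rho)}+\frac{2\mu^2}{\pi}|\Omega|\ \ge\ 2\mu(R-\rho)-C\log L.\tag{2.1}$$

*Proof.* Put $\delta=L^{-4}$, $r_0=\rho+\delta$ and $r_1=R-\delta$. We may assume $r_0<r_1$, since otherwise (2.1) is trivial.

**Step 1: energy.** The function $v=\log^+|f|$ is Lipschitz and subharmonic, and it vanishes on $D_{1/L}$. Define
$$E(r)=\int_{D_r}|\nabla v|^2,\qquad X=\sqrt E,\qquad N(r)=\frac1{2\pi}\int_0^{2\pi}v(re^{i\theta})\,d\theta .$$
Cauchy–Schwarz along rays gives
$$\int_0^{2\pi}v(re^{i\theta})^2\,d\theta\le E(r)\log L.\tag{2.2}$$
Combining (2.2) with the submean inequality for $v^2$ on discs of radius $\delta$ gives the first bound below. Caccioppoli's inequality gives the second:
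$$H(r-\delta)\le L^5X(r),\qquad X(r-\delta)\le L^5H(r)\qquad(r_0\le r\le R).\tag{2.3}$$
In particular,
$$\log\frac{X(r_1)}{X(r_0)}\le\log\frac{H(R)}{H(\rho)}+10\log L\le3L.\tag{2.4}$$

**Step 2: the set of large gradient.** Put $\lambda(r)=L^{-3}X(r)$ and
$$S=\{z:\ r_0<|z|<r_1,\ \ |f(z)|>1,\ \ |f'(z)/f(z)|>\lambda(|z|)\}.$$
On the rest of this annulus, $|\nabla v|\le\lambda$ almost everywhere. We claim that
$$|S|\le2|\Omega|+CL^{-3}.\tag{2.5}$$

Call $r$ *regular* if $[r-9\delta,r+9\delta]\subset[r_0,r_1]$ and $X(r+9\delta)\le2X(r-9\delta)$. By (2.4), the integral of the nonnegative function $\log X(r+9\delta)-\log X(r-9\delta)$ over $[r_0+9\delta,r_1-9\delta]$ is at most $54\delta L$. So the irregular radii in $[r_0,r_1]$ have measure $O(L^{-3})$.

Take a grid of squares of side $\delta$. Suppose a square $Q$ contains a point $z_0\in S$ with $r=|z_0|$ regular, and put $Y=L^5X(r+9\delta)$. By (2.3), $Y\ge L^{200}$ and $|f|\le e^Y$ on $D(z_0,8\delta)$. On $Q\cap S$,
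$$\delta|f'/f|\ge L^{-7}X(r-9\delta)\ge\tfrac12L^{-12}Y\ge Y^{0.9}.$$
Lemma 5, rescaled, gives $|Q\cap\Omega|\ge\frac12|Q\cap S|-L^{-3}|Q|$. Summing over these squares proves (2.5).

**Step 3: an inequality on each circle.** The following holds for almost every $r\in(r_0,r_1)$. Let $S_r=S\cap\{|z|=r\}$, and let $\Theta=\Theta(r)$ be its length. Parametrize the circle by arclength $s$, starting at a minimum point of $v$. Collapse the complement of $S_r$ by setting
$$\sigma(s)=\int_0^s1_{S_r},\qquad V(\sigma(s))=\int_0^s1_{S_r}v_s .$$
Then $V$ is Lipschitz on $[0,\Theta]$, with $V(0)=0$ and $\int V'^2=\int_{S_r}v_s^2$. Since $v_s$ has integral zero, $|V(\Theta)|\le2\pi\lambda$.

Subtract a linear function from $V$ to obtain $\widetilde V$ vanishing at both endpoints. Then $\|\widetilde V'\|_2\le\|V'\|_2$, and $0\le v\le|\widetilde V\circ\sigma|+N+4\pi\lambda$. Wirtinger's inequality on $[0,\Theta]$ gives
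$$\|v\|_{L^2(S_r)}\le\frac\Theta\pi\|v_s\|_{L^2(S_r)}+(N+4\pi\lambda)\sqrt\Theta .$$
Since $\Delta v^2=2|\nabla v|^2$, we have $E(r)=\int_{|z|=r}vv_r\,ds$. Also $E'(r)=\int_{|z|=r}(v_r^2+v_s^2)\,ds$. Splitting the circle into $S_r$ and its complement, we obtain
$$X^2\le\frac{\Theta E'}{2\pi}+(N+4\pi\lambda)\sqrt{\Theta E'}+2\pi\lambda N,
\qquad N'\le\lambda+\frac{\sqrt{\Theta E'}}{2\pi r}.\tag{2.6}$$

Put
$$y=\sqrt{\frac{\Theta X'}{\pi X}},\qquad \nu=\sqrt{2\pi}\,\frac NX .$$
By (2.2), $\nu\le\sqrt{\log L}$. The first inequality of (2.6) becomes $1\le y^2+\nu y+CL^{-3}(y+\nu)$. Treating $y\le1$ and $y>1$ separately, we get
$$y(1+\nu)\ge1-L^{-2}.\tag{2.7}$$
The second inequality of (2.6) becomes
$$\nu'\le CL^{-3}+\frac yr-\nu\frac{X'}X.\tag{2.8}$$

**Step 4: integration.** Let $\Phi=\log X-2\nu-\nu^2/2$, a Lipschitz function on $[r_0,r_1]$. By (2.8),
$$\Phi'\ge(1+\nu)^2\frac{X'}X-\frac{2y(1+\nu)}r-L^{-2}.$$
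By the arithmetic–geometric mean inequality,
$$(1+\nu)^2\frac{X'}X+\frac{\mu^2\Theta}\pi\ge2\mu y(1+\nu).$$
Since $\mu\ge1/r$, these inequalities and (2.7) give
$$\Phi'+\frac{\mu^2\Theta}{\pi}\ge2\Big(\mu-\frac1r\Big)(1-L^{-2})-L^{-2}\ge2\mu-\frac2r-1 .$$
Integrating over $[r_0,r_1]$ and using $\nu\le\sqrt{\log L}$, we find
$$\log\frac{X(r_1)}{X(r_0)}+\frac{\mu^2}\pi|S|\ge2\mu(R-\rho)-C\log L .$$
Now apply (2.4) and (2.5). ∎

## 3. Proof of Theorem 4

### 3.1. The lower bound

Write $u=\operatorname{Re}f$ with $f(0)=0$. Put $M(r)=\max_{|z|=r}|f|$ and $R=1-L^{-2}$. Borel–Carathéodory gives $M(R)\le2L^2e^BM(1/2)$. Since $\log M$ is convex in $\log r$,
$$\log\frac{M(R)}{M(1/L)}\le CB\log L.\tag{3.1}$$
By the same convexity, the continuous function $\beta(r)=\log(M(r)/M(r/2))$ is nondecreasing. Let $\rho$ be the least $r\in[2/L,R]$ with $\beta(r)\ge L^{200}$. If there is none, put $\rho=R$.

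If $\rho>2/L$, then $\beta(\rho)\le L^{200}$. Borel–Carathéodory gives
$$\sup_{D_\rho}|u|\le e^{2\beta(\rho)}M(\rho/4)\le2e^{2\beta(\rho)}\sup_{D_{\rho/2}}|u|.$$
So (1.3) yields
$$|\{u<0\}\cap D_\rho|\ge\frac{c\rho^2}{\log L}\ge\frac{\pi\rho}L-C\frac{\log L}{L^2}.\tag{3.2}$$
The inequality between the outer terms is trivial if $\rho=2/L$. If $\rho=R$, it already proves the lower bound.

Otherwise, multiply $f$ by a positive constant so that $M(\rho/2)=1$. By (3.1), Proposition 6 applies and $\log H(R)\le L+C\log L$. Taking $\mu=L$ gives
$$|\{u<0\}\cap\{\rho<|z|<R\}|\ge\frac\pi{2L}-\frac{\pi\rho}L-C\frac{\log L}{L^2}.$$
Adding (3.2) proves the lower bound.

### 3.2. The limit shape

Consider a sequence with $L\to\infty$ and area asymptotic to $\pi/(2L)$. Let $m$ be a weak subsequential limit of the normalized area measures. It suffices to show that $m$ is length measure on some radius.

By (3.2), $\rho\to0$. Keep the normalization $M(\rho/2)=1$, and write $H=\log M$. By (3.1) and Helly's theorem, we may assume that $L^{-1}\log H(r)$ converges on $(0,1)$ to a nondecreasing function $s(r)\in[0,1]$. Proposition 6 with $\mu=\tau L$ gives
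$$s(r')-s(r)+\tau^2m\{r\le|z|\le r'\}\ge2\tau(r'-r)\tag{3.3}$$
for $0<r<r'<1$ and $1/2\le\tau\le2$.

Let $F(r)=m(\overline{D_r})$. Taking $\tau=1$ shows that $s(r)+F(r)-2r$ is nondecreasing on the set of continuity points of $F$. It lies between $-2r$ and $2-2r$, so it vanishes on that set. For such radii, (3.3) is therefore an equality at $\tau=1$. Differentiating in $\tau$ gives $F(r')-F(r)=r'-r$. It follows that
$$F(r)=s(r)=r\qquad(0<r<1).\tag{3.4}$$

Now fix $r\in(0,1)$. Let $a_k$ be a maximum point of $|f|$ on $|z|=r$ for the $k$-th function. Pass to a subsequence with $a_k\to a$. For $r<r'<1$ and $0<\epsilon<r/2$, put $b_k=(r-2\epsilon)a_k/r$ and $b=\lim b_k$.

Apply Proposition 6 to $f(b_k+z)/M(r-\epsilon)$, with $\mu=L$ and radii $2\epsilon$ and $r'-r+2\epsilon$. This function has modulus at most $1$ on $D_\epsilon$. At the inner radius its logarithmic maximum is $H(r)-H(r-\epsilon)=e^{(r+o(1))L}$. At the outer radius it is at most $H(r')=e^{(r'+o(1))L}$. In the original coordinates, $\Omega$ lies in $\{|z|>r-\epsilon-1/L\}$. Passing to the limit gives
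$$m\big(\overline{D(b,r'-r+2\epsilon)}\cap\{|z|\ge r-\epsilon\}\big)\ge r'-r.$$
Let $\epsilon\downarrow0$. By (3.4),
$$m\big(\overline{D(a,r'-r)}\cap\{|z|\ge r\}\big)\ge r'-r=m\{r\le|z|\le r'\}.$$
Thus $m$-almost every $z$ with $r\le|z|\le r'$ satisfies $|z-a|\le r'-r$. Using all rational $r'$, we see that $m$-almost every $z$ with $|z|\ge r$ satisfies $|z-a|\le|z|-|a|$. Such a point lies on the ray from $0$ through $a$. Since $r$ is arbitrary, $m$ is carried by one radius. By (3.4) it is length measure there.

### 3.3. Sharpness

We use a classical entire function [PS, Part III, Problems 158–160], of the kind also used in [NPS] and [KLR]. Let $\Pi=\{x+iy:x>0,\ |y|<\pi\}$. There is an entire function $\mathcal E$ with
$$|\mathcal E(\zeta)-1_\Pi(\zeta)\exp(e^\zeta)|\le C_0\qquad(\zeta\in\mathbb C).$$
Indeed, $\exp(e^\zeta)$ decays doubly exponentially within distance $1$ of $\partial\Pi$. Its Cauchy integral over $\partial\Pi$ is therefore bounded. With the appropriate sign, the jump of that integral cancels the jump of $1_\Pi\exp(e^\zeta)$.

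Fix $x_0>0$ with $\operatorname{Re}\mathcal E(x_0)\ge C_0+3$. For large $\ell$ put
$$G(z)=\mathcal E(x_0)-\mathcal E(x_0+\ell z).$$
Then, for some absolute $C_1\ge e$,
$$G(0)=0,\qquad |G(z)|\le\exp(C_1e^\ell)\quad(|z|\le1+1/\ell).\tag{3.5}$$
If $\operatorname{Re}G(z)<2$, then $\zeta=x+iy=x_0+\ell z$ lies in $\Pi$ and $\operatorname{Re}\exp(e^\zeta)>1$. Hence
$$x>0,\qquad|y|<\pi/2,\qquad\cos(e^x\sin y)>0.$$
For fixed $x$, the set of such $y$ has length
$$\frac\pi2+\int_0^1\frac{\operatorname{sgn}\cos(e^xs)}{\sqrt{1-s^2}}\,ds=\frac\pi2+O(e^{-x/2}).$$
To see the error bound, estimate the part $s>1-e^{-x}$ trivially. On the rest use the second mean value theorem, noting that the numerator has a primitive of size $O(e^{-x})$. Integrating over $0<x<x_0+\ell$ gives
$$|\{z\in\mathbb D:\operatorname{Re}G(z)<2\}|\le\frac{\pi}{2\ell}+\frac C{\ell^2}.\tag{3.6}$$
If $C_1e^\ell=B$, then $u=\operatorname{Re}G$ is $B$-doubling on $\mathbb D$, by (3.5) and (3.6). This completes the proof of Theorem 4. ∎

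## 4. Proof of Theorem 1

### 4.1. Lower bound and limit shape

For a polynomial $P$ of degree at most $n$, write $P^*(z)=z^n\overline{P(1/\bar z)}$. If $p=\prod(z-a_j)\in\mathcal P_n$, then $p^*=\prod(1-\bar a_jz)$. Therefore
$$U:=\log|p^*|\ \text{ is harmonic in }\mathbb D,\qquad U(0)=0,\qquad \log|p|\le U\ \text{ in }\mathbb D.\tag{4.1}$$

**Lemma 7.** Let $n$ be large. Let $q$ be a nonconstant polynomial of degree at most $n$ with no zeros in $D(b,r)$. Then $\log|q/q(b)|$ is $2n$-doubling on $D(b,(1-1/n)r)$. Consequently, if $|q(b)|\le t$, then
$$|\{|q|<t\}\cap D(b,r)|\ge(1-o(1))\frac{\pi r^2}{2\log n},\tag{4.2}$$
where $o(1)$ depends only on $n$.

*Proof.* We may take $b=0$, $r=1$ and $q(0)=1$. Put $u=\log|q|$, $R=1-1/n$ and $\alpha=\sup_{D_{R/2}}|u|$. Factoring $q$ gives $|u|\le n\log n$ on $D_R$. This proves the doubling bound if $\alpha\ge5^{-n}$.

If $\alpha<5^{-n}$, Borel–Carathéodory gives $|\log q|\le2\alpha$ on $D_{R/4}$, so $|q-1|\le4\alpha$ there. Since $\deg(q-1)\le n$, we get $|q-1|\le4^{n+1}\alpha\le1/2$ on $D_R$. Hence $|u|\le2\cdot4^{n+1}\alpha\le e^{2n}\alpha$ on $D_R$.

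Theorem 4 now gives (4.2). ∎

Let $t\ge1$, let $B$ be as in Theorem 1, and put $L=\log B$. We may assume $|\Lambda_p(t)|<1/2$. Then $p\ne z^n$, so $p^*$ is nonconstant. We claim that $U$ is $2B$-doubling on $D_R$ for some $R\in[1-L^{-2},1)$.

If $B=n$, this is Lemma 7. If $B=\log(n/\log t)$, take $R=1-L^{-2}$. Then $|U|\le2n\log L$ on $D_R$. Also $\sup_{D_{R/2}}|U|\ge\log t$, since otherwise $D_{R/2}\subset\Lambda_p(t)$. The ratio of these bounds is $2e^B\log L\le e^{2B}$, which proves the claim.

By (4.1), $\Lambda_p(t)$ contains $\{U<0\}\cap D_R$, so Theorem 4 gives the lower bound. If $|\Lambda_p(t)|\sim\pi/(2L)$, these two sets differ by area $o(1/L)$, and Theorem 4 also gives the limit shape.

### 4.2. Upper bound

As in [Pe], we exploit the fact that at level $1$ a very small multiple of a suitable harmonic function suffices. To put the zeros on $\mathbb T$, we use Schur's classical construction $P+P^*$.

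Put $K=B/L^3$ and choose $\ell$ by $C_1e^\ell=K$. Thus $\ell=L-3\log L-O(1)$. With $G$ as in §3.3, set
$$\tau=\log t+e^{-K},\qquad g=\tau G.$$
We have $\log t\le ne^{-B}$ and $n\ge B=e^L$. So (3.5) gives
$$|g|\le ne^{K-B}+1\le n/L^3\qquad(|z|\le1+1/\ell).$$
Let $P$ be the Taylor polynomial of $e^g$ of order $d=\lfloor n/2\rfloor$. By Cauchy's estimates, on $\overline{\mathbb D}$,
$$|P-e^g|\le\ell\,e^{n/L^3}(1+1/\ell)^{-d}\le e^{-n/(3L)}.$$
Since $|e^g|\ge e^{-n/L^3}$, the polynomial $P$ has no zeros in $\overline{\mathbb D}$. Also $P(0)=1$.

Let $p=P+P^*$. This polynomial is monic of degree $n$. The quotient $P^*/P$ is holomorphic in $\mathbb D$, unimodular on $\mathbb T$, and zero at the origin. So $p$ has no zeros in $\mathbb D$. Since $p=p^*$, all its zeros lie on $\mathbb T$.

For $|z|\le1-L^{-2}$ we have
$$|P^*(z)|\le|z|^{n-d}\max_{\mathbb T}|P|\le2\exp\big(n/L^3-n/(2L^2)\big).$$
It follows that $|pe^{-g}-1|\le e^{-n/(3L^2)}\le\frac12e^{-K}$, and hence
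$$\log|p|\ge\tau\operatorname{Re}G-e^{-K}\qquad(|z|\le1-L^{-2}).\tag{4.3}$$
The right side exceeds $\log t$ wherever $\operatorname{Re}G\ge2$.

For $|z|\ge(1-L^{-2})^{-1}$, the identity $|p(z)|=|z|^n|p(1/\bar z)|$ and (4.3) give
$$\log|p(z)|\ge n/L^2-n/L^3-1>\log t.$$
The remaining annulus has area $O(L^{-2})$. By (3.6),
$$\kappa_n^{\mathbb T}(t)\le\frac\pi{2\ell}+\frac C{L^2}\le\frac\pi{2L}+C\frac{\log L}{L^2}.$$
This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

We first show that a small lemniscate which avoids a neighbourhood of the origin cannot beat that of $z^n-1$. We then show that every minimizer at a level $t\le t_-$ avoids such a neighbourhood.

Let $z_1(w),\dots,z_n(w)$ be the roots of $p(z)=w$. They are locally holomorphic away from the finitely many critical values, and
$$|\Lambda_p(t)|=\int_{D_t}\sum_j|z_j'(w)|^2\,dA(w).\tag{5.1}$$

### 5.1. Rigidity

**Proposition 8.** For each $\delta\in(0,1)$ there are $\epsilon_0>0$ and $n_0$ with the following property. Let $n\ge n_0$, $0<t\le1$ and $p\in\mathcal P_n$. Suppose
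$$\Lambda_p(t)\cap D_\delta=\emptyset,\qquad A:=|\Lambda_p(t)|\le\min\{\epsilon_0,A_n(t)\}.$$
Then $p=z^n-\omega$ with $|\omega|=1$.

*Proof.* Here constants may depend on $\delta$. Put $\gamma=p(0)$, so that $t\le|\gamma|\le1$. For $w\in D_t$ we have $\delta\le|z_j(w)|\le2$ and $\prod_j|z_j(w)|=|w-\gamma|$. Write
$$\log|z_j|=\xi+h_j,\qquad \xi(w)=\frac1n\log|w-\gamma|.$$
Then $\sum_jh_j=0$, $\delta\le e^\xi\le2$ and $|h_j|\le C$. Define
$$\phi=\Big(\sum_jh_j^2\Big)^{1/2},\qquad I(s)=\int_{D_s}\sum_j|\nabla h_j|^2,\qquad I=I(t),$$
$$T=\frac1\pi\int_{D_t}\frac{dA}{|w-\gamma|^2}=\log\frac1{1-t^2/|\gamma|^2},\qquad A^*=\frac1n\int_{D_t}|w-\gamma|^{2/n-2}\,dA .$$

**Step 1: expansion of the area.** Formula (5.1) reads
$$A=\int_{D_t}\sum_je^{2\xi+2h_j}|\nabla\xi+\nabla h_j|^2.\tag{5.2}$$
Since $\sum\nabla h_j=0$ and $|\nabla\xi|=1/(n|w-\gamma|)$, this gives $A\ge\delta^2(\pi T/n+I)$. In particular $T$ and $I$ are finite, and
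$$T\le C\epsilon_0n,\qquad \delta^2\pi T/n\le A^*\le4\pi T/n\le CA.\tag{5.3}$$
The circular means of $|1+w|^{2/n-2}$ increase with the radius in $\mathbb D$. Hence
$$A_n(t)\le|\gamma|^{2-2/n}A^*\le|\gamma|A^*.\tag{5.4}$$
Together with $A\le A_n(t)$ and (5.3), this gives $|\gamma|\ge c$.

Now expand the square in (5.2). For the term in $|\nabla\xi|^2$, use $\sum e^{2h_j}\ge n$. In the cross term, replace $e^{2h_j}$ by $e^{2h_j}-1=O(|h_j|)$, which is allowed because $\sum\nabla h_j=0$. Young's inequality gives
$$A\ge A^*+\frac{\delta^2}2I-C\int_{D_t}\phi^2|\nabla\xi|^2.\tag{5.5}$$

**Step 2: a Poincaré inequality on the branched cover.** We adapt the standard energy-decay argument of Morrey and Almgren. The function $h(z)=\log|z|-\xi(p(z))$ is harmonic on $\Lambda_p(t)$, and $h_j=h\circ z_j$.

Suppose $s<t$ is not the modulus of a critical value. By the maximum principle, each component of $\{|p|<s\}$ is bounded by a single smooth Jordan curve. Near it, use the coordinates $\sigma+i\theta=\log p$. Along the curve, $\theta$ increases by $2\pi k$ for some $k\le n$, and $\int h_\sigma\,d\theta=0$. Let $\bar h$ be the $\theta$-mean of $h$ on the curve. Wirtinger's inequality gives
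$$\int hh_\sigma\,d\theta=\int(h-\bar h)h_\sigma\,d\theta\le k\|h_\theta\|_2\|h_\sigma\|_2\le\frac n2\int(h_\theta^2+h_\sigma^2)\,d\theta .$$
Summing over components and using Green's formula, we get $2I(s)\le nsI'(s)$.

Put $J(s)=\int_0^{2\pi}\phi(se^{i\theta})^2d\theta$. Green's formula also gives $sJ'(s)=2I(s)$. Thus $J'\le nI'$ except at finitely many radii. Both $J$ and $I$ are continuous, so $J(s)\le2\pi\phi(0)^2+nI$. Writing $\operatorname{avg}$ for the mean over $D_t$, we conclude that
$$\operatorname{avg}\phi^2\le\phi(0)^2+\frac{n}{2\pi}I.\tag{5.6}$$

**Step 3: inserting the weight.** We have $|\nabla\phi|^2\le\sum|\nabla h_j|^2$, so $\phi\in W^{1,2}(D_t)$. Put $\psi=\phi-\operatorname{avg}\phi$. The planar Sobolev–Poincaré inequality [GT, Lemmas 7.12 and 7.16] gives
$$(\operatorname{avg}|\psi|^{2q})^{1/q}\le Cq\int_{D_t}|\nabla\psi|^2\le CqI\qquad(q\ge1).$$
Let $W$ be $|w-\gamma|^{-2}$ divided by its mean over $D_t$. Then
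$$W\le\Big(\frac{|\gamma|+t}{|\gamma|-t}\Big)^2\le16e^{2T}.$$
Taking $q=1+T$ and using Jensen's inequality, we obtain
$$\operatorname{avg}(\psi^2W)\le\big(\operatorname{avg}(|\psi|^{2q}W)\big)^{1/q}\le C(1+T)I.$$
For small $\epsilon_0$ we have $T\le n$. Together with (5.6), this yields
$$\int_{D_t}\phi^2|\nabla\xi|^2=\frac{\pi T}{n^2}\operatorname{avg}(\phi^2W)\le\frac{CT}{n^2}\big(\phi(0)^2+nI\big).\tag{5.7}$$

**Step 4: conclusion.** The zeros $a_j$ of $p$ satisfy $\delta\le|a_j|\le1$. Since $|\gamma|\ge c$,
$$\phi(0)^2\le\sum_j\log^2|a_j|\le C\log\frac1{|\gamma|}\le C(1-|\gamma|).$$
Combining this with (5.3), (5.4), (5.5) and (5.7) gives
$$0\ge A-A_n(t)\ge\Big(1-\frac Cn\Big)(1-|\gamma|)A^*+\Big(\frac{\delta^2}2-C\epsilon_0\Big)I .$$
For small $\epsilon_0$ and large $n$, this forces $|\gamma|=1$ and $I=0$. Then $h$ is locally constant, so $(p(z)-\gamma)/z^n$ has constant modulus on an open set. It is therefore constant, and $p=z^n+\gamma$. ∎

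### 5.2. Minimizers avoid the origin

From (1.1) we have, for $0<t<1$,
$$(1-t)^{2/n}\,\frac\pi n\log\frac1{1-t^2}\le A_n(t)\le4^{1/n}\,\frac\pi n\log\frac1{1-t^2}.\tag{5.8}$$

**Lemma 9.** Let $0<\varepsilon<1/2$ and $\delta=\varepsilon/100$. Suppose $n\ge n_0(\varepsilon)$, $0<t\le t_-$, $p\in\mathcal P_n$, and $A:=|\Lambda_p(t)|\le A_n(t)$. Then $\Lambda_p(t)\cap D_\delta=\emptyset$.

*Proof.* By (5.8),
$$A\le(1-\varepsilon)\frac{\pi}{2\log n}.\tag{5.9}$$
Let $U$ be as in (4.1). If $U(b)\le\log t$ for some $b\in\mathbb D$, then $p^*$ is nonconstant, and (4.2) gives
$$A\ge(1-o(1))\frac{\pi(1-|b|)^2}{2\log n}.\tag{5.10}$$

*Case 1: $t\ge1-1/n$.* By (5.9) and (5.10), $U>\log t$ on $D_{2\delta}$. Harnack's inequality gives $|p|\le e^U\le t^{-2}\le2$ on $D_\delta$. Since $A=o(1)$, there is a point within distance $o(1)$ of the origin where $|p|\ge t$. Cauchy's estimate then gives $|p(0)|\ge1-o(1)$. Every zero has modulus at least $|p(0)|$, so $p$ has no zeros in $D_{1-\delta}$. If $b\in\Lambda_p(t)\cap D_\delta$, then (4.2) for $p$ on $D(b,1-2\delta)$ contradicts (5.9).

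*Case 2: $n^{-2}\le t\le1-1/n$.* Now $A\le Ct^2(\log n)/n$ by (5.8). So (5.10) gives $U>\log t$ on $D_{1/2}$. By Harnack's inequality, $U\le\frac1{12}|\log t|$ on $D_{1/50}$. Hence $|p|\le n^{1/6}$ there.

If $p$ had a zero in $D_{1/100}$, Schwarz's lemma would give a disc of radius $tn^{-1/6}/100$ inside $\Lambda_p(t)$. Its area exceeds our bound for $A$. So $p$ has no zeros in $D_{1/100}$, and (4.2) shows that $\Lambda_p(t)$ misses $D_{1/200}\supset D_\delta$.

*Case 3: $t\le n^{-2}$.* By (1.1),
$$A\le\frac{\pi t^2}{n}(1-n^{-2})^{-2}\le4n^{-5}.\tag{5.11}$$
By (4.2), every point of $\Lambda_p(t)$ is within $n^{-2}$ of a zero of $p$. Thus $\Lambda_p(t)\subset D_{1+n^{-2}}$, and each component has diameter at most $2/n$.

Suppose some component meets $D_\delta$. It then lies in $D_{1/2}$, and $p$ maps it onto $D_t$. So for every $w\in D_t$, one root $z_j(w)$ lies in $D_{1/2}$. Hadamard's inequality for the Vandermonde determinant gives
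$$\prod_j|p'(z_j)|\le\prod_j\sum_{k=0}^{n-1}|z_j|^{2k}\le\tfrac43\,n^{n-1}(1+n^{-2})^{2n^2}\le10\,n^{n-1}.$$
By the arithmetic–geometric mean inequality, $\sum_j|z_j'|^2\ge n^{-1}(n/10)^{2/n}$. Then (5.1) contradicts (5.11) for large $n$. ∎

### 5.3. Completion of the proof

Every minimizer has area at most $A_n(t)$. Part (a) therefore follows from Lemma 9, (5.9) and Proposition 8.

For $t_+\le t\le1$, (5.8) and Theorem 1 give
$$A_n(t)\ge A_n(t_+)=(1+2\varepsilon+o(1))\frac\pi{2\log n}>\kappa_n(1)\ge\kappa_n(t).$$
This proves (b).

For $t\le t_-$, formula (1.2) follows from (a) and (5.8). For $t_-\le t\le1$, monotonicity in $t$ places both sides of (1.2) between $(1-2\varepsilon-o(1))\pi/(2\log n)$ and $(1+o(1))\pi/(2\log n)$. Let $\varepsilon\to0$. ∎

## 6. Proof of Theorem 3

By Theorem 2(a) with $\varepsilon=1/4$, we may assume $1-1/n\le t\le1$. Let $p$ be a minimizer and put $\Lambda=\Lambda_p(t)$. By Theorem 1, $|\Lambda|\le2/\log n$. If $\Lambda$ misses $D_{1/100}$, Proposition 8 finishes the proof. So assume that $\Lambda$ meets $D_{1/100}$.

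**Step 1: $p$ is almost constant near the origin.** Let $U$ be as in (4.1). We claim that
$$|U|\le n^{-1/2}\quad\text{on }D_{1/10}.\tag{6.1}$$
If $U>\log t$ on $D_{1/5}$, this follows from Harnack's inequality. Otherwise $U(b)=\log t$ for some $b\in D_{1/5}$. We have $|U-\log t|\le Cn$ on $D(b,3/5)$, and $D(b,3/10)\supset D_{1/10}$. If (6.1) failed, $U-\log t$ would be $(C\log n)$-doubling on $D(b,3/5)$. Then (1.3) would give $|\Lambda|\ge c/\log\log n$, a contradiction. This proves (6.1).

Put $u=\log|p|$. For every zero $a$ of $p$ and every $z\in D_{1/10}$,
$$u(z)\le U(z)+\log\Big|\frac{z-a}{1-\bar az}\Big|\le n^{-1/2}-c(1-|a|).$$
Since $|\Lambda|$ is small, $u\ge\log t$ at some point of $D_{1/20}$. Hence $1-|a|\le Cn^{-1/2}$ for every zero $a$.

The function $n^{-1/2}-u$ is therefore harmonic and nonnegative in $D_{1/10}$. It is at most $2n^{-1/2}$ at a point of $D_{1/20}$. Harnack's inequality and the gradient estimate give
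$$|\nabla u|\le Cn^{-1/2}\quad\text{on }D_{1/20}.\tag{6.2}$$

**Step 2: moving a zero removes area near the origin.** Suppose $p$ has a zero in $\mathbb D$. After a rotation it is $a=1-\eta$, with $0<\eta\le Cn^{-1/2}$. Put
$$\tilde p(z)=p(z)\frac{z-1}{z-a},\qquad\tilde\Lambda=\Lambda_{\tilde p}(t),\qquad\Gamma=(\Lambda\setminus\tilde\Lambda)\cap D_{1/20}.$$
On $D_{1/20}$ we have $|\tilde p|\ge e^{\eta/2}|p|$. We claim that
$$|\Gamma|\ge c\,\eta\sqrt n/\log n.\tag{6.3}$$

If $\tilde\Lambda$ misses $D_{1/40}$, then $\Gamma\supset\Lambda\cap D_{1/40}$. Since $\Lambda$ meets $D_{1/100}$, (4.2) gives $|\Gamma|\ge c/\log n$. This implies (6.3).

Otherwise, the minimum principle shows that every circle $|z|=r$ with $1/40<r<1/20$ meets $\tilde\Lambda$. Each such circle contains a point where $u<\log t-\eta/2$. Since $|\Lambda|$ is small, for at least half of these radii the circle also contains a point where $u\ge\log t$. By (6.2), it then contains an arc of length at least $c\eta\sqrt n$ on which $\log t-\eta/2<u<\log t$. This arc lies in $\Gamma$. Integrating in $r$ proves (6.3).

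**Step 3: the area added elsewhere is $O(\eta)$.** The inequality $|\tilde p|<|p|$ requires $\operatorname{Re}z>1-\eta/2$. Hence
$$|\tilde\Lambda\cap\mathbb D|\le|\Lambda\cap\mathbb D|-|\Gamma|+\eta .$$
If $|z|\ge1$, then $|z/a-1|\ge|z-a|$, and $|z/a-\zeta|\ge|z-\zeta|$ for every $|\zeta|\le1$. Thus $|\tilde p(z/a)|\ge|p(z)|$, and so
$$|\tilde\Lambda\setminus\mathbb D|\le a^{-2}|\Lambda\setminus\mathbb D|+\pi(a^{-2}-1)\le|\Lambda\setminus\mathbb D|+C\eta .$$
Adding the two estimates and using (6.3), we obtain
$$|\tilde\Lambda|\le|\Lambda|-c\,\eta\sqrt n/\log n+C\eta<|\Lambda|$$
for large $n$. Since $\tilde p\in\mathcal P_n$, this contradicts minimality. ∎
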